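# The integral Deligne–Riemann–Roch isomorphism and its Quillen norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every universal relation between determinants of cohomology predicted by the Grothendieck–Riemann–Roch formula holds integrally, as a functorial isomorphism of line bundles. This applies to flat, locally projective, local complete intersection families of any dimension over any base scheme. It gives a Deligne–Riemann–Roch isomorphism with the smallest possible denominator. We compute its Quillen norm in every dimension. We also extend Pappas's integral Riemann–Roch theorem to all characteristics.

## 1. Introduction

Deligne [De] asked for a canonical isomorphism of line bundles lifting the Riemann–Roch formula for $c_1(\det Rf_*E)$. Eriksson and Freixas i Montplet [EF1] state his program as three problems:

1. represent fibre integrals of Chern classes by line bundles;
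2. construct and characterize the isomorphism, and determine its denominator;
3. compute its norm for the Quillen metric.

The best previous results are the following.

- Deligne solved all three problems for smooth curves, with denominator 12.
- The first problem is solved by Elkik [El] and in [EF1].
- In [EF2], a canonical isomorphism of **Q**-line bundles is constructed and characterized in all dimensions. Its denominator is not determined, and its norm is left for later work.
- Pappas [Pa] proved the formula with the Todd denominator for smooth quasi-projective varieties in characteristic zero. This is an equality of classes, and he suggested looking for a functorial version.
- Rössler [Rö] obtained canonical Adams–Riemann–Roch isomorphisms with explicit exponents for certain smooth projective morphisms.
- The arithmetic Riemann–Roch theorem [GS2] computes isometry classes of **Q**-line bundles, without singling out an isomorphism.

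We solve the denominator problem and the norm problem in all dimensions.

### Notation

Let $K$ be nonconnective K-theory, let $\mathbf K=\Omega^\infty K$, and let $\mathbf K_n$ be its rank $n$ part. Perfect complexes give points of $\mathbf K(X)$. Isomorphisms and exact sequences give paths. For $r=(r_1,\dots,r_m)$ put $\mathbf K_r=\prod_j\mathbf K_{r_j}$.

An *operation in dimension* $d\ge0$ is a map of sheaves of spaces $x:\mathbf K_d\times\mathbf K_r\to\mathbf K$, written $x(T,E)$. Every polynomial in exterior powers, symmetric powers, duals and determinants defines one (§2). Put
$$RR(x)=\big(\operatorname{ch}(x)\operatorname{td}(T)\big)_{d+1}\in\mathbf Q[c_i(T),c_i(E_j)].$$
All Chern classes here are independent variables, including those above the rank. Call $x$ *null* if $RR(x)=0$.

A *family* is a flat, finitely presented, locally projective, local complete intersection morphism $f:X\to S$ with fibres of pure dimension $d$. Let $T_f$ be the dual of its cotangent complex. For $E\in\mathbf K_r(X)$ put
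$$\lambda_f(x)=\det Rf_*\,x(T_f,E).$$
A *sign* is a locally constant function $S\to\{\pm1\}$.

A *line variable* is a rank one variable that enters only through its determinant. Let $y(T,E,L)$ be an operation in dimension $d-1$ with a line variable $L$. Define an operation in dimension $d$ by $\partial y=(1-L^{-1})\,y(T-L,E,L)$. Then
$$RR(\partial y)=c_1(L)\,RR(y)(T-L,E,L).\tag{1.1}$$
If $D\subset X$ is a relative effective Cartier divisor and $L=\mathcal O(D)$, the Koszul and normal bundle sequences give
$$\lambda_{X/S}(\partial y)\simeq\lambda_{D/S}(y).\tag{1.2}$$

### Results

**Theorem A.** *For an operation $x$, the following are equivalent.*

1. *$x$ is null.*
2. *$\lambda_f(x)$ has degree zero for every family over $\mathbf P^1_{\mathbf C}$ and every $E$.*
3. *There are trivializations $\theta_x$ of $\lambda_f(x)$, for all families over all schemes and all $E$, compatible with base change, isomorphisms of families, and paths in $\mathbf K_r(X)$.*

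*The trivializations we construct are canonical up to sign. Up to sign, they have these properties:*

- (a) *they are additive in $x$ and under disjoint unions of families;*
- (b) *if $x'$ is null and $x(T,E)=x'(T,\psi(E))$ for a map $\psi:\mathbf K_r\to\mathbf K_{r'}$, then $\theta_x(E)=\theta_{x'}(\psi(E))$;*
- (c) *if $y$ is null, then (1.2) carries $\theta_{\partial y}$ to $\theta_y$.*

For an integral polynomial $Q$ of degree $d+1$ in the Chern classes, let $Q^\gamma$ be obtained by replacing each $c_i(E)$ by $\gamma^i(E-\operatorname{rk}E)$, and likewise for $T$. Define the intersection bundle $\langle Q\rangle=\lambda_f(Q^\gamma)$. For vector bundles it is naturally isomorphic to Elkik's (§5.5). Let
$$t_n=\prod_p p^{\lfloor n/(p-1)\rfloor},\qquad (t_1,t_2,t_3,t_4,\dots)=(2,12,24,720,\dots).$$

**Corollary B.** *For every family and every perfect complex $E$ of constant rank there is an isomorphism of line bundles*
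$$\Theta:\ \big\langle t_{d+1}(\operatorname{ch}(E)\operatorname{td}(T_f))_{d+1}\big\rangle\ \xrightarrow{\ \sim\ }\ (\det Rf_*E)^{\otimes t_{d+1}}.$$
*It commutes with arbitrary base change and is additive in exact sequences up to sign. The exponent is optimal: if $(\det Rf_*\mathcal O)^{\otimes n}\simeq\langle Q(T_f)\rangle$ for one integral $Q$ and all families, then $t_{d+1}$ divides $n$.*

Theorem A often gives smaller exponents for particular relations. For families of surfaces it gives
$$\big(\lambda_f(\omega^{m})\otimes\lambda_f(\mathcal O)^{2m-1}\big)^{2}\simeq\langle c_1(\omega)^3\rangle^{m(m-1)(2m-1)/6}.$$
Pappas asked for a canonical version of this relation with exponent 24.

Call an operation *polynomial* if it lies in the ring generated by exterior powers and determinants of the variables and their duals. For such $x$, metrics on the bundles give a Quillen metric on $\lambda(x)$ (§6.2), normalized as in [GS2]. In particular $\langle Q\rangle$ is metrized. By [BGS1], its curvature is the fibre integral of $Q$ evaluated on Chern forms. Let $R$ be the Gillet–Soulé additive genus, defined by
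$$R(z)=\sum_{n\ \mathrm{odd}}\Big(2\zeta'(-n)+\zeta(-n)\sum_{j=1}^n\frac1j\Big)\frac{z^n}{n!}.$$

**Theorem C.** *Let $X$ be a smooth projective complex variety with a Kähler metric, $E$ a tuple of hermitian vector bundles, and $x$ a null polynomial operation.*

1. *We have $\log\|\theta_x\|^2=\int_X\operatorname{ch}(x)\operatorname{td}(T_X)R(T_X)$. In particular*
$$\log\|\Theta\|^2=t_{d+1}\int_X\operatorname{ch}(E)\operatorname{td}(T_X)R(T_X).$$
2. *Any system of trivializations satisfying Theorem A(3) and (a)–(c) agrees with $\theta$ up to sign on all such $(X,E,x)$.*

**Theorem D.** *Let $f:X\to S$ be a projective morphism of smooth quasi-projective varieties over any field, with $d=\dim X-\dim S\ge0$. For $E\in K_0(X)$,*
$$t_{d+n}\operatorname{ch}_n(f_*E)=f_*\big(t_{d+n}(\operatorname{ch}(E)\operatorname{td}(T_f))_{d+n}\big)\quad\text{in }CH^n(S),$$
*where both expressions are read as integral polynomials in Chern classes.*

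**Method and scope.** We give each family a fundamental class in algebraic cobordism modulo weights at least 2. The corresponding space is a disjoint union of classifying stacks of split tori over **Z**. A line bundle on such a stack is determined by a character, so there is no room for torsion. The use of cobordism for integral Riemann–Roch goes back to [Pa] and, in topology, to [Ma].

We rely on recent preprints: the integral Hopkins–Morel theorem of Bachmann and Hopkins, and the motivic cohomology of singular schemes developed by Bouis. They are stated in §2. We do not compare $\Theta\otimes\mathbf Q$ with the isomorphism of [EF2]. The axiomatic uniqueness statement is proved only for smooth complex varieties.

## 2. Results used

We use standard Thom spectra and Gysin maps in the motivic category $SH$ [BHo, DJK]. Write $f_j$ and $s_j$ for effective covers and slices, and $H\mathbf Z$ for Spitzweck's motivic cohomology spectrum. We orient $KGL$ by Koszul complexes, so its Gysin maps induce direct images on $K_0$.

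**(R1)** On affine schemes, $\mathbf K$ and $BGL_c$ are left Kan extended from smooth **Z**-algebras [EHKSY, Appendix A]. The same holds for their finite products, since the colimits involved are sifted. On smooth **Z**-schemes, $\mathbf K_n$ is motivically equivalent to $BGL$ [MV].

Hence, as in [Ri], homotopy classes of operations are the integral power series in the $\gamma$-classes of the variables. Since $K_1(\mathbf Z)=\{\pm1\}$, every self-homotopy of an operation is $\{-1\}\cdot y$ for an operation $y$. It acts on $\lambda_f(x)$ by $(-1)^{\chi(X_s,y)}$. So the homotopy class of $x$ determines $\lambda_f(x)$ up to an isomorphism that is unique up to sign.

**(R2)** Let $a_1,a_2,\dots$ be polynomial generators of the Lazard ring $\mathbb L$. Over **Z** and over any field,
$$MGL/(a_1,a_2,\dots)\simeq H\mathbf Z.$$
This is due to Bachmann–Hopkins [BH], and to Hopkins–Morel and Hoyois [Ho] away from the characteristic. It implies $s_jMGL\simeq\Sigma^{2j,j}H\mathbf Z\otimes\mathbb L_j$ [Sp]. Also $s_jKGL\simeq\Sigma^{2j,j}H\mathbf Z$ [Ba], and $H\mathbf Z=s_0\mathbf 1$ [BHo, Appendix B], so $[H\mathbf Z,H\mathbf Z]=\mathbf Z$.

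**(R3)** Let $B$ be smooth over **Z**, and let $\mathrm{Sch}_B$ be the category of separated $B$-schemes of finite type. An object $F\in SH(B)$ represents a presheaf of spectra on smooth $B$-schemes. Let $F^\sharp$ be the pro-cdh sheafification of its left Kan extension to $\mathrm{Sch}_B$. This functor is exact and commutes with restriction along smooth maps $B'\to B$.

Over **Z** we have $KGL^\sharp=K$ [KS], and $(\Sigma^{0,j}H\mathbf Z)^\sharp$ is Bouis's motivic complex $\mathbf Z(j)$ [Bo2, Corollary C]. These complexes have the following properties.

- They agree with the classical ones on smooth **Z**-schemes [BK].
- They send regular blow-up squares to cartesian squares, and satisfy the projective bundle formula [Bo2, Theorems A and F].
- $\mathbf Z(0)=R\Gamma_{\rm cdh}(-,\mathbf Z)$ [Bo1, Theorem D].
- $R\Gamma_{\rm Nis}(-,\mathbf G_m)[-1]\to\mathbf Z(1)$ is an isomorphism in degrees at most 3 [Bo2, Example 2.15].

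Finally, $H^3(\operatorname{Spec}\mathbf Z,\mathbf Z(1))=0$, and $H^{2j-1}(\operatorname{Spec}\mathbf Z,\mathbf Z(j))=0$ for $j\ne1$. The case $j=2$ is $SK_1(\mathbf Z)=0$, and the others hold for degree reasons.

## 3. Truncated theories on singular schemes

In this section $P$ and $V$ are products of projective spaces over **Z**. For $F\in SH(\mathbf Z)$ put $F_P=(\Sigma^{T_P}F|_P)^\sharp$, a sheaf on $\mathrm{Sch}_P$.

Call $F$ *good* if it admits an $MGL$-module structure, $f_2F=0$, and each $s_jF$ is a finite sum of copies of $\Sigma^{2j,j}H\mathbf Z$. Maps between good spectra need not be $MGL$-linear. The basic example is $k=KGL/f_2KGL$.

**Lemma 3.1.** *Let $F$ be good.*

1. *For $Y$ smooth over $P$, we have $F_P(Y)=\operatorname{Map}(Y^{-T_P},F)$.*
2. *$F_P$ sends regular blow-up squares to cartesian squares.*
3. *For the projection $q:P\times V\to P$, the Gysin map extends to $q_*:F_{P\times V}(Y\times V)\to F_P(Y)$. It is natural in $Y\in\mathrm{Sch}_P$ and in $F$, and transitive in $V$.*
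4. *The restrictions $F_P(Y\times\mathbf P^1)\to F_P(Y)$ at $0$ and $\infty$ are naturally homotopic.*

*Proof.* Let $\nu$ be a vector bundle of rank $n$. For smooth $Y$, the Thom spectrum $Y^{-\nu}$ is $(-n)$-effective. So $(\Sigma^\nu F)^\sharp$ depends only on $f_{-n}F$, which is a finite extension of slices. For a slice, the Thom isomorphism gives a finite sum of shifts of a complex $\mathbf Z(j)$. Thus (1) and (2) follow from (R3).

The same dévissage and the projective bundle formula show that the canonical map
$$(q_*\Sigma^\nu F)^\sharp(Y)\longrightarrow(\Sigma^\nu F)^\sharp(Y\times V)\tag{3.1}$$
is an equivalence for every vector bundle $\nu$ on $P\times V$. To obtain (3), invert (3.1) and apply $\sharp$ to the trace $q_*\Sigma^{T_V}q^*\to\mathrm{id}$. For (4), take $V=\mathbf P^1$ and $\nu=T_P$. The two sections induce homotopic maps $q_*q^*\to\mathrm{id}$ in $SH(P)$. ∎

The Thom isomorphism and Bott periodicity identify $KGL_P$ with $K$. This gives a map $K\to k_P$. The equivalence (3.1) also holds for $KGL$, by the projective bundle formula in K-theory.

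On smooth $P$-schemes, the Gysin map and $Rq_*$ are $K$-linear maps from the free $K$-module $K(-\times V)$ to $K$. They agree on a basis, so they are $K$-linearly homotopic. Fix such a homotopy for each $q$. By (3.1) it extends to $\mathrm{Sch}_P$. Thus $K\to k_P$ commutes with push-forwards.

Two $K$-linear homotopies differ by
$$z\longmapsto\{-1\}\cdot Rq_*(zw)\qquad\text{for some }w\in K_0(P\times V).\tag{3.2}$$
In particular, the chosen homotopies are transitive up to terms of this form.

**Lemma 3.2.**

1. *$\Omega^\infty k^\sharp$ is the stack of graded line bundles, and $\mathbf K\to\Omega^\infty k^\sharp$ is $(\operatorname{rk},\det)$.*
2. *Let $F$ be good and let $\varphi:F\to k$ satisfy $s_1\varphi=0$. For $\xi\in\Omega^\infty F^\sharp(S)$, the line bundle $\varphi(\xi)$ has a trivialization $\tau_\varphi(\xi)$, natural in $(S,\xi)$. Such a natural trivialization is unique up to sign.*

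*Proof.* For good $F$ there is a fibre sequence
$$\mathbf Z(1)[2]^{\oplus b}\to F^\sharp\to\mathbf Z(0)^{\oplus a}.$$
By (R3), $\Omega^\infty F^\sharp$ is a Zariski stack of groupoids with automorphism group $\mathbf G_m^b$. Its sheaf of components injects into $\mathbf Z^a$. Every element of $\mathbf Z^a$ lifts to a point over **Z**, since $H^3(\operatorname{Spec}\mathbf Z,\mathbf Z(1))=0$. Therefore
$$\Omega^\infty F^\sharp\simeq\coprod_{\mathbf Z^a}B\mathbf G_m^b .$$

For $F=k$ we have $a=b=1$. The map from $\mathbf K$ is the rank on the sheaf $\pi_0$. On $\pi_1$ it is an endomorphism of $\mathbf G_m$ that is bijective on **Q**-points, hence an automorphism. So $\Omega^\infty k^\sharp$ is the 1-truncation of the Zariski sheaf $\mathbf K$. The stack of graded lines is also this truncation, which proves (1).

Since $\operatorname{Pic}\mathbf Z=0$, a line bundle on $B\mathbf G_m^b$ is determined by its character. In (2) this character is $s_1\varphi\in\mathbf Z^b$, which is zero. The units on each component are $\pm1$. ∎

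## 4. Natural classes of regular immersions

Fix $P$, an integer $c\ge1$, and ranks $r$. Fix also a scheme $V$ with a divisor $\Delta$, of one of three kinds:

- $V$ is a product of projective spaces and $\Delta=\emptyset$;
- $V=\operatorname{Spec}\mathbf Z\sqcup\operatorname{Spec}\mathbf Z$ and $\Delta=\emptyset$;
- $V$ is the total space of $\mathcal O(1,-1)$ on $\mathbf P^a\times\mathbf P^b$, and $\Delta$ is the zero section.

A *pair* consists of:

- a scheme $Y\in\mathrm{Sch}_P$;
- a regular closed immersion $i:X\to Y$ of codimension $c$, possibly empty, with normal bundle $N$;
- a point $E\in\mathbf K_r(X)$;
- a map $v:X\to V$ such that $v^{-1}\Delta$ is an effective Cartier divisor.

A morphism of pairs is a $P$-map $Y'\to Y$ together with an identification of $(X',E',v')$ with the pullback of $(X,E,v)$. The resulting squares are Tor-independent, because both immersions are regular of codimension $c$. A pair is *smooth* if $Y$ is smooth over $P$ and $X$ is smooth over $P\times V$.

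For a presheaf of spectra $H$ on $\mathrm{Sch}_P$, put
$$\operatorname{Nat}(H)=\operatorname{fib}\Big(\lim_{\text{pairs}}H(Y)\to H(P)\Big),$$
where the map evaluates at the pair $\emptyset\subset P$. Its points are called *natural classes*. They are coherently trivialized on all pairs with $X$ empty. Pullback from $P$ splits the evaluation map, so $\operatorname{Nat}(H)$ is a summand of the limit.

For example, let $y$ be a power series in the $\gamma$-classes of $N$ and $E$ with coefficients in $K_0(P\times V)$. By Tor-independent base change, $i_*y$ is a natural $K$-class.

Let $U\in SH(\mathbf Z)$ be the Thom spectrum of $N-T_P$ over $P\times V\times BGL_c\times\mathbf K_r$.

**Lemma 4.1.** *Let $F$ be good.*

1. *Each map $\xi:U\to F$ gives a natural $F_P$-class whose value on a smooth pair is the Gysin image of $\xi|_X$.*
2. *Two natural $F_P$-classes are homotopic if they have the same value in $\pi_0F_P(Y)$ on every smooth pair.*
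3. *Every element of $\pi_1\operatorname{Nat}(k_P)$ is the image of $\{-1\}\cdot i_*y$, for some $y$ as above.*

*Proof.* Put $H=F_P$, and write $H(A,B)$ for the fibre of $H(A)\to H(B)$.

*Zero sections.* Let $\mathcal D$ be the category of those $X\in\mathrm{Sch}_{P\times V}$ on which $\Delta$ pulls back to a Cartier divisor. Put $\Gamma=BGL_c\times\mathbf K_r$. Consider the limit of
$$H\big(\mathbf P(N\oplus1),\mathbf P(N)\big)$$
over $X\in\mathcal D$ and $(N,E)\in\Gamma(X)$. This expression is a Zariski sheaf on $\mathcal D_{/\Gamma}$. By (R1), the sheaf $\Gamma$ on $\mathcal D$ is the colimit of the smooth $P\times V$-schemes mapping to it. So the limit may be taken over those schemes alone. By Lemma 3.1(1) it equals $\operatorname{Map}(U,F)$.

Evaluate a natural class on the zero sections $X\subset\mathbf P(N\oplus1)$, and use its trivialization on $\mathbf P(N)$. This defines
$$\rho:\operatorname{Nat}(H)\to\operatorname{Map}(U,F).$$

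*Deformation.* We show that $\rho$ is injective on homotopy groups. The argument follows the construction of Gysin maps without $\mathbf A^1$-invariance [AHI, Ta].

Given a pair, let $W$ be the blow-up of $Y\times\mathbf P^1$ along $X\times0$. Then $X\times\mathbf P^1\subset W$ is again a pair, functorially in the given one. The fibre of $W$ at $\infty$ is $Y$. Its fibre at $0$ is the union of $\mathbf P(N\oplus1)$ and $Y'=\operatorname{Bl}_XY$ along $\mathbf P(N)$, and $Y'$ misses $X\times\mathbf P^1$.

Apply Lemma 3.1(2) to the blow-ups $W$ and $Y'$. This gives a natural fibre sequence
$$H(Y\times\mathbf P^1,Y\times0)\to H(W,Y')\to H\big(\mathbf P(N\oplus1),\mathbf P(N)\big).$$
By Lemma 3.1(4), restriction to $\infty$ is naturally null on the first term. It therefore factors through a natural map
$$g:H\big(\mathbf P(N\oplus1),\mathbf P(N)\big)\to H(Y).$$
The source vanishes when $X$ is empty, so $g$ induces a map $\operatorname{Map}(U,F)\to\operatorname{Nat}(H)$.

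A natural class $\alpha$, evaluated on $W$, gives a natural element of $H(W,Y')$. Its two restrictions are $\rho\alpha$ and $\alpha$. So $g\rho$, viewed as a map to $\lim H(Y)$, is the inclusion of the summand $\operatorname{Nat}(H)$. This proves injectivity.

*Proof of (1).* Take $g\xi$. For a smooth pair, homotopy purity turns $\xi|_{X\times\mathbf P^1}$ into a class on $W$ supported on $X\times\mathbf P^1$, hence into an element of $H(W,Y')$. By transversality, its two restrictions are $\xi|_X$ and the Gysin image of $\xi|_X$.

*Proof of (2).* The module $MGL\wedge U$ is a sum of modules $\Sigma^{2w,w}MGL$, with finitely many summands in weights $w\le1$. Since $f_2F=0$, the spectrum $\operatorname{Map}(U,F)$ is unchanged when $BGL_c$ and the factors of $\mathbf K_r$ are replaced by large finite Grassmannians. So $\rho\alpha$ is determined by its value on one smooth zero section. There, the relative group injects into $\pi_0H(\mathbf P(N\oplus1))$ by the projective bundle formula for $MGL$-modules. Now use the injectivity of $\rho$.

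*Proof of (3).* The group $\pi_1\operatorname{Map}(S^{2w,w},k)$ is built from subquotients of $H^{2j-1}(\operatorname{Spec}\mathbf Z,\mathbf Z(j))$ for $0\le j\le1-w$. It vanishes for $w>0$. For $w\le0$ it injects into $\pi_1k^\sharp(\mathbf Z)=K_1(\mathbf Z)$. In both cases $K_1(\mathbf Z)$ maps onto it.

Hence $\pi_1\operatorname{Map}(U,KGL)\to\pi_1\operatorname{Map}(U,k)$ is surjective. Every element of the source is $\{-1\}\cdot y$ times the Thom class, and its image is $\rho(\{-1\}\cdot i_*y)$. Use the injectivity of $\rho$ once more. ∎

## 5. Proof of Theorem A and Corollary B

We first prove (1)⇒(3). Families and points of $\mathbf K_r(X)$ descend along filtered colimits of base rings, and natural trivializations glue. So it suffices to treat affine bases $S$ of finite type over **Z**.

### 5.1. Certificates

A *certificate* for a natural $K$-class $\alpha$ is a triple $(F,a,\varphi)$. Here $F$ is good, $a$ is a natural $F_P$-class, and $\varphi:F\to k$ is a map. We require that $s_1\varphi=0$ and that $\varphi(a)$ be homotopic to the image of $\alpha$ in $\operatorname{Nat}(k_P)$.

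Choose such a homotopy $h$. For a pair with $Y=P\times S$ and projection $\pi:Y\to S$, §3 gives a natural trivialization
$$\det R\pi_*\alpha\ \overset{h}{\simeq}\ \varphi(\pi_*a)\ \overset{\tau_\varphi}{\simeq}\ \mathcal O_S.\tag{5.1}$$
By Lemma 4.1(3), changing $h$ multiplies (5.1) by $(-1)^{\operatorname{rk}R\pi_*i_*y}$ for a universal $y$. Together with the uniqueness in Lemma 3.2(2), this proves the following.

**Comparison principle.** *Two certificates $(F,a,\varphi)$ and $(F',a',\varphi')$ for $\alpha$ give the same trivialization up to sign if there is a map $u:F\to F'$ with $u(a)\simeq a'$ and $\varphi'u\simeq\varphi$.*

By Lemma 4.1(2), the condition $u(a)\simeq a'$ can be checked in cohomology groups of smooth pairs.

### 5.2. The cobordism certificate

Let $M$ be the Thom spectrum of $-T$ over $\mathbf K_d\times\mathbf K_r$. By [BHo, §16],
$$M\simeq\Sigma^{-2d,-d}MGL\wedge(BGL^m)_+ .$$
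This is a sum of spectra $\Sigma^{2w,w}MGL$ with $w\ge-d$, finitely many for each $w$. By (R2), $\bar M=M/f_2M$ is good.

An operation $x$, multiplied by the Thom class of $-T$, gives a map $M\to KGL$, hence a map $\varphi_x:\bar M\to k$. The composite
$$M\to KGL\xrightarrow{\operatorname{ch}_1}\Sigma^{2,1}H\mathbf Q$$
is $RR(x)$ times the Thom class. On $s_1$, the map $\operatorname{ch}_1$ is rationalization. Since $s_1\varphi_x$ is a vector of integers, **$s_1\varphi_x=0$ whenever $x$ is null.** Fix a null $x$ and a trivialization $\tau_{\varphi_x}$.

Take $V=\operatorname{Spec}\mathbf Z$ and $c=\dim P-d\ge1$. The point $(T_P-N,E)$ induces a map $U\to\bar M$. Lemma 4.1(1) gives a natural class $[X\subset Y]$. On a smooth pair, under the Thom isomorphisms, it is the Gysin image of the class of $E$ in $(MGL\wedge BGL^m_+)^{0,0}(X)$.

Put $\alpha_x=i_*x(T_P-N,E)$. On smooth pairs, $\alpha_x$ and $\varphi_x[X\subset Y]$ agree, since the Gysin map of $KGL$ is the direct image. By Lemma 4.1(2), the triple $(\bar M,[X\subset Y],\varphi_x)$ is a certificate for $\alpha_x$. Fix a homotopy $h_P$ for each $P$.

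Now let $e:X\hookrightarrow P\times S$ be a closed embedding of a family. It is regular of codimension $c$, and remains so after any base change. The triangle $T_f\to T_P|_X\to N$ identifies $\lambda_f(x)$ with $\det R\pi_*\alpha_x$. So (5.1) gives a trivialization $\theta_e$, natural in the embedded family and in $E$.

### 5.3. Independence of the embedding

Let $V$ be a product of projective spaces. For any pair, the graph of $v$ is a regular immersion $i':X\to Y\times V$. Its normal bundle fits into an exact sequence $0\to T_V\to N'\to N\to0$. This gives a natural homotopy$$Rq_*i'_*\,x(T_{P\times V}-N',E)\simeq\alpha_x .$$
For embedded families it respects the identifications with $\lambda_f(x)$. This follows from the $3\times3$ diagram formed by the two tangent triangles and their kernel $T_V=T_V$.

The natural classes $q_*[X\subset Y\times V]$ and $[X\subset Y]$ agree on smooth pairs, by functoriality of Gysin maps. So there is a natural homotopy $\eta$ between them. The displayed homotopy, $q_*h_{P\times V}$, $\varphi_x\eta$ and $h_P$ form a loop in $\operatorname{Nat}(k_P)$.

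The trivialization $\tau_{\varphi_x}$ is natural, so it is compatible with $\pi_*\eta$. Lemma 4.1(3) and (3.2) therefore give
$$\theta_{(e,v)}=(-1)^{\chi(X_s,y)}\,\theta_e ,$$
where the universal expression $y$ depends only on $x$, $P$ and $V$.

Let $e_1,e_2$ be embeddings into $\mathbf P^{n_1}_S,\mathbf P^{n_2}_S$, with $n_i>d$ and hyperplane bundles $H_1,H_2$. Comparing both with the product embedding gives
$$\theta_{e_1}/\theta_{e_2}=(-1)^{\chi(X_s,\ y_{n_1,n_2}(T_f,E,H_1,H_2))}.\tag{5.2}$$
Monomials of $\gamma$-degree greater than $d$ vanish on a $d$-dimensional fibre. So we may take $y_{n_1,n_2}$ to be a polynomial.

To remove the sign, use only embeddings whose hyperplane bundle is a $2^d$-th power $A^{2^d}$. These exist locally on $S$. We have $A^{2^d}-1\equiv(A-1)^{2^d}\pmod 2$ and $2^d>d$. So we may set $H_1=H_2=1$ in (5.2). The ratio is then a sign $\varepsilon_{n_1,n_2}(X,E)$, which is defined for every family and commutes with base change.

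For such an embedding $e$ into $\mathbf P^n_S$, put
$$\theta_x=\theta_e\prod_{d<j<n}\varepsilon_{j,j+1}(X,E).$$
This expression has the same value for any two such embeddings into $\mathbf P^n_S$ and $\mathbf P^{n+1}_S$. Composing with linear inclusions shows that it is independent of $e$. So it glues and is natural. This proves (1)⇒(3). Every choice made changes $\theta_x$ only by a sign.

### 5.4. Properties (a)–(c)

Each is local on $S$ and follows from the comparison principle.

(a) The direct sum of two certificates gives the tensor product of their trivializations, up to sign. For additivity in $x$, take $u$ to be the diagonal $\bar M\to\bar M\oplus\bar M$. For disjoint unions, let $V$ be two points, so that $v$ records a decomposition $X=X_1\sqcup X_2$. Take $u$ to be the sum map. On smooth pairs, $[X_1\subset Y]+[X_2\subset Y]=[X\subset Y]$.

(b) Take $u$ to be induced by $\mathrm{id}\wedge\psi_+$.

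(c) Write $\mathcal O(D)$ as a ratio of globally generated line bundles. Its canonical section defines a map $v$ to a scheme $V$ of the third kind, with $D=v^{-1}\Delta$.

For every pair of this kind, put $D=v^{-1}\Delta$ and $L=\mathcal O(D)$. Then $D\subset Y$ is regular of codimension $c+1$. The Koszul and normal bundle sequences give a natural homotopy
$$\alpha_{\partial y}(X\subset Y)\simeq\alpha_y(D\subset Y),$$
which induces (1.2) on embedded families.

Let $u$ be induced by the zero section $\operatorname{Th}(-T)\to\operatorname{Th}(L-T)$ and the change of variable $T'=T-L$. The K-theory Euler class of $L$ is $1-L^{-1}$, so $\varphi_yu\simeq\varphi_{\partial y}$. As a map of $MGL$-modules, $u$ is cap product with $c_1(L)$. On smooth pairs, the projection formula gives $u[X\subset Y]=[D\subset Y]$. This proves (c).

### 5.5. The converse and the corollary

The implication (3)⇒(2) is clear. Assume (2). Let $A$ be a smooth connected projective complex variety of dimension $d+1$, with virtual bundles $E$ and a very ample bundle $H$.

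A general divisor $X\subset A\times\mathbf P^1$ of class $L=H^n\boxtimes\mathcal O(1)$, $n\ge1$, is a family over $\mathbf P^1$ with $T_f=T_A-L$. By Grothendieck–Riemann–Roch,
$$0=\deg\lambda_f(x)=\int_{A\times\mathbf P^1}c_1(L)\,RR(x)(T_A-L,E).$$
The right side is a polynomial in $n$ with constant term $\int_ARR(x)(T_A,E)$. So all these characteristic numbers vanish. Products of projective spaces with virtual bundles span $MU_*(BU^m)\otimes\mathbf Q$, which is dual to the ring of characteristic classes. Hence $RR(x)=0$, and Theorem A is proved. ∎

*Proof of Corollary B.* The exact denominator of $\operatorname{td}_n$ is $t_n$ [Hi, Lemma 1.7.3]. Also $(i+1)!\mid t_i$ and $t_it_j\mid t_{i+j}$ [Pa, Lemma 2.1]. So $Q=t_{d+1}RR(E)$ is integral. The operation $t_{d+1}E-Q^\gamma$ is null, and its trivialization is $\Theta$.

The null operation $Q^\gamma(E'+E'')-Q^\gamma(E')-Q^\gamma(E'')$ gives the additivity isomorphism for $\langle Q\rangle$. The map $\Theta$ respects it up to sign, by (a), (b) and naturality in paths.

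For optimality, apply (2)⇒(1) to $n-Q^\gamma$, for the $Q$ in the statement. It shows that $n\operatorname{td}_{d+1}$ is integral. ∎

**Comparison with Elkik's bundles.** By Theorem A, $\langle Q\rangle\simeq\lambda_f(y)$ naturally whenever $\operatorname{ch}(y)=Q+{}$higher terms. For a vector bundle $E$ of rank $n\ge1$, put
$$\sigma_l(E)=\sum_j(-1)^{n+l-1-j}\binom{n+l-1}{j}\operatorname{Sym}^jE .$$
This is the direct image of $(\mathcal O(1)-1)^{n+l-1}$ from $\mathbf P(E)$. So the Segre intersection bundles of [EF1, §§6.1 and 7.1] are $\lambda_f(\prod_i\sigma_{l_i}(E_i))$.

Let $h_j$ be the complete symmetric function of the classes $L_i-1$, where the $L_i$ are the K-theoretic Chern roots. The identity $\sum_j z^j\operatorname{Sym}^jE=\sum_jh_jz^j(1-z)^{-n-j}$ gives $\sigma_l=\sum_j\binom{n-1}{j-l}h_j$. Thus $\operatorname{ch}\sigma_l$ begins with the $l$-th Segre class, as required.

## 6. Proof of Theorem C

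### 6.1. A vanishing criterion

**Proposition 6.1.** *Suppose given elements $a_x(X,E)$ of an abelian group. Here $x$ runs over null polynomial operations in all dimensions $d$, and $(X,E)$ over isomorphism classes of smooth projective complex $d$-folds with tuples of vector bundles. Assume:*

- (i) *$a$ is additive in $x$ and under disjoint unions;*
- (ii) *$a$ is compatible with permuting variables, adding unused variables, and replacing a line variable by a product of two;*
- (iii) *$a_{\partial y}(X,E,\mathcal O(D))=a_y(D,E|_D,\mathcal O(D)|_D)$ for smooth divisors $D$;*
- (iv) *$a$ vanishes when $(X,E)$ comes from a smooth projective **Z**-scheme with vector bundles.*

*Then $a=0$.*

*Proof.* We use induction on $d$, for all ranks at once. The case $d=0$ follows from (i) and (iv).

Let $W$ be smooth projective of dimension $d+1$, with bundles $E$ and a map to $\mathbf P^1$. Suppose one fibre $X$ is smooth, and another is a transverse union of smooth divisors $A$ and $B$. Put $D=A\cap B$.

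Write $x_L=(1-L^{-1})x(T-L,E)$. The null operation
$$z=x_{L_1L_2}-x_{L_1}-x_{L_2}$$
is a Laurent polynomial in $L_1,L_2$. It vanishes at $L_1=1$ and at $L_2=1$. Hence
$$z=(1-L_1^{-1})(1-L_2^{-1})\,w(T-L_1-L_2,E,L_1,L_2)$$
for a polynomial operation $w$ in dimension $d-1$. By (1.1), $w$ is null.

Evaluate on $W$ with $L_1=\mathcal O(A)$ and $L_2=\mathcal O(B)$, so that $L_1L_2\simeq\mathcal O(X)$. Conditions (i)–(iii) and induction give
$$a_x(X)-a_x(A)-a_x(B)=a_w(D)=0.$$
Applying this to the blow-up of $A\times\mathbf P^1$ along $D\times0$ gives $a_x(\mathbf P(N_{D/A}\oplus1))=0$, with the bundles pulled back from $D$. So $a_x$ satisfies the double point relation
$$[X]=[A]+[B]-[\mathbf P(N_{D/A}\oplus1)].$$

Any $(X,E)$ is pulled back from a product $G$ of Grassmannians, carrying twisted tautological bundles defined over **Z**. Double point relations present the algebraic cobordism group $\Omega_d(G_{\mathbf C})$ [LP, Theorem 1]. So $a_x$ factors through this group.

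By [LM], $\Omega_*(G_{\mathbf C})\otimes_{\mathbb L}\mathbf Z=CH_*(G_{\mathbf C})$. By graded Nakayama, $\Omega_*(G_{\mathbf C})$ is generated over $\mathbb L$ by Bott–Samelson resolutions of Schubert varieties. The ring $\mathbb L$ is generated by projective spaces and Milnor hypersurfaces. All these varieties are smooth and projective over **Z**, and their maps to $G$ are defined over **Z**. Now apply (iv). ∎

For Theorem C(2), apply the proposition to the ratio of the two systems, viewed in $\mathbf C^\times/\{\pm1\}$. Condition (iv) holds because $\mathbf Z^\times=\{\pm1\}$.

### 6.2. Metrics

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\tilde A(X)=\bigoplus_pA^{p,p}(X)/(\operatorname{im}\partial+\operatorname{im}\bar\partial)$.

Bott–Chern classes extend to the virtual category of vector bundles [De, §5], which is the fundamental groupoid of $\mathbf K(X)$. Thus a path $\omega:G\to G'$ between virtual hermitian bundles has a class $\widetilde{\operatorname{ch}}(\omega)\in\tilde A(X)$. This class is additive, commutes with pullback, and satisfies $dd^c\widetilde{\operatorname{ch}}(\omega)=\operatorname{ch}G'-\operatorname{ch}G$. The anomaly formula [BGS1] gives
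$$-\log\|\lambda(\omega)\|^2=\int_X\widetilde{\operatorname{ch}}(\omega)\operatorname{td}(T_X).\tag{6.1}$$

**Lemma 6.2.** *Suppose $\beta\in\tilde A^{p,p}$ is attached, compatibly with pullback, to every short exact sequence and tuple of hermitian bundles of fixed ranks on smooth projective varieties. Suppose $dd^c\beta=0$, and $\beta$ vanishes when all the data are orthogonal sums of line bundles. Then $\beta=0$.*

*Proof.* By the $\partial\bar\partial$-lemma, $\beta$ lies in $H^{p,p}$. So it is constant in families over $\mathbf P^1$, and its vanishing can be checked on flag bundles. There the data are completely filtered. Over $\mathbf P^1$ they deform to their associated graded, with orthogonal metrics. ∎

Metrize exterior powers so that wedges of an orthonormal basis are orthonormal. On vector bundles, a polynomial operation is naturally a virtual sum of tensor products of exterior powers of the bundles and their duals. This defines the Quillen metric on $\lambda(x)$.

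Let $\omega$ be a universal path over **Z** between two such expressions. On orthogonal sums of line bundles, both expressions split orthogonally into monomials in those line bundles. As in (R1), $\omega$ differs from the path matching equal monomials by a loop $\{-1\}\cdot y$. This loop has order at most two, so its Bott–Chern class is zero. Therefore:

$(*)$ *Universal paths have zero Bott–Chern class on orthogonal sums of line bundles.*

By Lemma 6.2 and (6.1), the metric on $\lambda(x)$ does not depend on the expression chosen for $x$. It is additive in $x$ and compatible with the substitutions in Proposition 6.1(ii).

### 6.3. The norm

For a virtual hermitian bundle $G$, define a corrected metric on $\lambda(G)$ by
$$\|\cdot\|_{\rm c}^2=\|\cdot\|^2\exp\Big(-\int_X\operatorname{ch}(G)\operatorname{td}(T_X)R(T_X)\Big).$$
Put $a_x(X,E)=\log\|\theta_x\|_{\rm c}^2$. We must show that $a=0$.

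By the anomaly formulas [BGS1], changing the metrics on $T_X$ and $E$ changes $a_x$ by the integral of the Bott–Chern class of $RR(x)$, which is zero. So $a_x$ is independent of all metrics. Conditions (i) and (ii) of Proposition 6.1 follow from Theorem A and §6.2.

*Condition (iii).* Give $D$ the induced Kähler metric. Give $L=\mathcal O(D)$ a metric extending the quotient metric on the normal bundle, and let $s$ be its canonical section. For a virtual hermitian bundle $G$, let
$$\sigma:\lambda_X((1-L^{-1})G)\to\lambda_D(G|_D)$$
be the Koszul isomorphism. The Bismut–Lebeau theorem [BL], with the Koszul current computed in [BGS2], states that
$$-\log\|\sigma\|_{\rm c}^2=\int_X\log|s|^2\,\operatorname{ch}(G)\frac{\operatorname{td}(T_X)}{\operatorname{td}(L)}+\int_D\operatorname{ch}(G)\,\delta.\tag{6.2}$$
Here $\delta$ is the Bott–Chern class of the normal sequence, with $dd^c\delta=\operatorname{td}(T_D)-\operatorname{td}(T_X)/\operatorname{td}(L)$. The two $R$-genus terms of that theorem have been absorbed into the corrected metrics.

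Take $G=y(T_X-L,E,L)$, with $y$ null in dimension $d-1$. The form multiplying $\log|s|^2$ has $(d,d)$-component $RR(y)=0$, so the first integral vanishes.

The isomorphism (1.2) is $\sigma$ followed by $\lambda(\omega)$, where $\omega:G|_D\to y(T_D,E,L)$ is induced by the normal sequence. By (6.1) and (6.2), minus the logarithm of its squared corrected norm is $\int_D\beta$, where
$$\beta=\Big(\operatorname{ch}(G)\,\delta+\widetilde{\operatorname{ch}}(\omega)\operatorname{td}(T_D)\Big)^{(d-1,d-1)}.$$
This formula makes sense on any smooth projective variety carrying hermitian bundles $E$ and a hermitian exact sequence $0\to T'\to T\to L\to0$ of ranks $d-1,d,1$. In that generality,
$$dd^c\beta=RR(y)(T',E,L)-RR(y)(T-L,E,L)=0.$$
Both terms of $\beta$ vanish on orthogonal sums of line bundles, the second by $(*)$. Lemma 6.2 gives $\beta=0$. So (1.2) is an isometry for the corrected metrics, and Theorem A(c) gives (iii).

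*Condition (iv).* Let $f:\mathcal X\to\operatorname{Spec}\mathbf Z$ be smooth and projective, and choose conjugation-invariant metrics. The arithmetic Riemann–Roch theorem [GS2, Theorem 7] states that
$$\hat c_1\big(\lambda(x),\|\cdot\|_{\rm c}\big)=f_*\big(\widehat{\operatorname{ch}}(x)\,\widehat{\operatorname{td}}(T_f)\big)_{d+1}.$$
The arithmetic Chern character respects tensor products, duals and exterior powers [GS1]. So the right side is the push-forward of $RR(x)$ evaluated on arithmetic Chern classes, which is zero. By Theorem A, $\theta_x$ generates $\lambda(x)$ over **Z**. Hence $\|\theta_x\|_{\rm c}=1$.

Proposition 6.1 now gives $a=0$. For $x=t_{d+1}E-Q^\gamma$, the term $Q^\gamma$ contributes nothing to the integral in Theorem C, since $\operatorname{ch}(Q^\gamma)$ starts in degree $d+1$. This proves Theorem C. ∎

## 7. Proof of Theorem D

Write $\mathcal M^q(S)=MGL^{2q,q}(S)$. Choose generators of $\mathbb L$ such that $a_1=[\mathbf P^1]$ and $a_i$ has Todd genus zero for $i\ge2$. Let $I=(a_2,a_3,\dots)$. The orientation $\kappa:\mathcal M^*\to K_0[\beta^{\pm1}]$ commutes with push-forwards. It identifies its target with $(\mathcal M^*/I\mathcal M^*)[a_1^{-1}]$ [PPR].

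**Claim.** *In degrees $q\le0$, the kernel of $\kappa$ is $I\mathcal M^*(S)$.*

First, $MGL^{2q+i,q}(S)=0$ for all $i>0$. For large $q$ this follows from the connectivity of $MGL$ [Ho]. By (R2), the fibre of $MGL\to H\mathbf Z$ is built from spectra $\Sigma^{2w+s,w}MGL$ with $w\ge1$ and $s\ge0$. Descending induction on $q$ now gives the vanishing for all $q$, from the same vanishing for $H\mathbf Z$.

The Koszul filtration then gives $(MGL/I)^{2*,*}(S)=\mathcal M^*(S)/I\mathcal M^*(S)$. The cofibre of $a_1$ on $MGL/I$ is $H\mathbf Z$, which has no cohomology in negative weights. So multiplication by $a_1$ is bijective from degree $q$ to degree $q-1$ whenever $q\le0$. This proves the claim.

Let $\Gamma=\bigoplus_nt_n^{-1}\mathbf Zu^n$, a graded subring of $\mathbf Q[u]$. The series $(1-e^{-uz})/u$ lies in $\Gamma[[z]]$. It therefore defines an orientation, and a ring map $\tau:\mathcal M^*\to CH^*\otimes\Gamma$ with $\tau(a_1)=u$ and $\tau(I)=0$.

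Put $\operatorname{ch}_u=\sum u^n\operatorname{ch}_n$ and $\operatorname{td}_u=\sum u^n\operatorname{td}_n$. Both have coefficients in $\Gamma$. The Riemann–Roch theorem for a change of orientation [Pn] gives
$$\tau(f_*y)=f_*\big(\tau(y)\operatorname{td}_u(T_f)\big).$$

For $E\in K_0$, put $\ell(E)=\operatorname{rk}E-a_1c_1^{MGL}(E^\vee)\in\mathcal M^0$. The splitting principle gives $\kappa\ell(E)=E$ and $\tau\ell(E)=\operatorname{ch}_u(E)$.

The class $f_*\ell(E)-a_1^d\,\ell(f_*E)$ has degree $-d\le0$ and lies in $\ker\kappa$. By the claim, $\tau$ kills it. Hence
$$f_*\big(\operatorname{ch}_u(E)\operatorname{td}_u(T_f)\big)=u^d\operatorname{ch}_u(f_*E)\quad\text{in }CH^*(S)\otimes\Gamma.$$
Comparing coefficients of the basis element $u^{d+n}/t_{d+n}$ proves the theorem. ∎
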